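# On the normal generation of bicanonical and adjoint bundles on surfaces

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a smooth projective surface with canonical divisor $K$, and let $N$ be an ample divisor. This article gives a numerical criterion, in the spirit of Reider's theorem, for $K+N$ to embed $X$ as a projectively normal variety. The criterion holds on every surface and asks for no sections of $N$ or of $K$. Its main application is the case $N=K$:

*Let $X$ be a minimal surface of general type with $K^2\ge 1800$. Unless $X$ contains an irreducible curve $\Gamma$ with $K\cdot\Gamma\le 29$ and $\Gamma^2\le0$, the bicanonical map embeds $X$ as a projectively normal variety, and the canonical ring is generated in degree at most $3$.*

The normal generation of $mK$ on a minimal surface of general type was proved by Kodaira for $m\ge8$, by Bombieri for $m\ge6$ and by Ciliberto for $m\ge5$ (see [Ko], [Bo], [Ci]). The general results known to us that reach $m=2$ require $|K|$ to be base point free (see [GP1]). Sharp statements on the generators of the canonical ring have also depended on good canonical curves. Ciliberto [Ci], Green [G], and Gallego and Purnaprajna [GP2] treat regular surfaces with $|K|$ base point free. Franciosi [F2] obtains generation in degree at most $3$ for regular surfaces under a connectedness hypothesis on a canonical curve.

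The statement above assumes nothing about $|K|$ or the irregularity. It is optimal in two respects: $2K$ cannot be replaced by $K$, and degree $3$ cannot be replaced by degree $2$. Some condition on curves of low degree is also necessary.

For general adjoint bundles, Mukai conjectured that $K+mA$ is normally generated if $A$ is ample and $m\ge4$. This holds if $A$ is very ample (Ein and Lazarsfeld [EL]) or base point free (Bangere and Lacini [BL]). Caucci and Park [CP] recently showed that it can fail for $m=5$. For arbitrary ample $A$, combining [EL] with Reider's theorem [R] gives the normal generation of $4K+mA$ for $m\ge12$. Our Theorem 2.1 says that $K+N$ is normally generated as soon as $N-K$ is nef, $N^2\ge1800$, and $N$ has degree at least $30$ on every curve. With larger constants, it is enough that $N-\theta K$ be nef for some $\theta>4/5$.

We work on the blow-up of the diagonal of $X\times X$. Vanishing theorems and multiplier ideals on $X\times X$ are a familiar approach to multiplication maps (see for instance [LPP]). The positivity lemma of Bayer and Macrì [BM] provides a nef class on this blow-up, as in [B+] and [BFPS]. That class suffices when $N-K$ is positive enough, but the vanishing argument breaks down for $N=K$, already on double planes (Example 4.3). The new step is to mix the nef class with a divisor that is very singular along the diagonal and has very small class. We have no control of the singularities of this divisor. Nevertheless, we show that it confines the failure of surjectivity to a subscheme of $X$ of dimension at most one and of degree less than $N^2$. On such a subscheme the problem can be solved directly.

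Section 2 contains the proof of the criterion, and Section 3 applies it to canonical rings. Section 4 gives examples, and Section 5 deals with multiples of an ample divisor. We have not tried to optimize the constants. We do not treat higher syzygies, and we do not decide whether $K+mA$ is normally generated for all $m$ beyond a universal bound.

**Convention.** We work over $\mathbf C$. Throughout, $X$ is a smooth projective surface and $K=K_X$. Line bundles are often written additively. An ample line bundle is *normally generated* if its section ring is generated in degree $1$. It is then very ample and gives a projectively normal embedding (see [M]).

## 1. Preliminaries

We collect here the facts that will be used later.

**1.1.** Let $Y$ be the blow-up of $X\times X$ along the diagonal, with projections $p_1,p_2:Y\to X$. Its exceptional divisor is $\rho:E=\mathbf P(\Omega_X)\to X$. Put $\xi=-E|_E$, so that $\rho_*\mathcal O_E(j\xi)=S^j\Omega_X$. For a $\mathbf Q$-divisor $A$ on $X$ write $\widetilde A=p_1^*A+p_2^*A$. Then
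$$K_Y=\widetilde K+E,\qquad \widetilde A|_E=2\rho^*A .$$
The restriction map of $p_1^*L+p_2^*L'$ from $Y$ to $E$ is the multiplication map
$$H^0(L)\otimes H^0(L')\longrightarrow H^0(L+L').$$

**1.2.** Let $\mathfrak a\neq0$ be an ideal sheaf on a smooth projective variety $W$. Let $\nu:W'\to W$ be a log resolution, with $\mathfrak a\mathcal O_{W'}=\mathcal O(-F)$. For rational $a>0$ the multiplier ideal is
$$\mathcal J(\mathfrak a^a)=\nu_*\mathcal O(K_{W'/W}-\lfloor aF\rfloor).$$
If $g_1,\dots,g_r$ generate $\mathfrak a$ locally, this ideal consists of the $f$ for which $|f|^2(\sum|g_i|^2)^{-a}$ is locally integrable ([L], 9.3.D). If $M$ is a divisor and $\nu^*M-aF$ is nef and big, Kawamata–Viehweg vanishing gives
$$H^1(\mathcal O(K_W+M)\otimes\mathcal J(\mathfrak a^a))=0.$$

**1.3.** Let $D$ be an effective $\mathbf Q$-divisor on $Y$ whose support does not contain $E$. Let $\mathcal L$ be a line bundle such that $\mathcal L-K_Y-E-D$ is nef and big. Then *every section of $\mathcal L|_E\otimes\mathcal J(E,D|_E)$ extends to a section of $\mathcal L$* (compare [L], 9.5.A).

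Indeed, let $\mu:Y'\to Y$ be a log resolution of $D+E$, let $E'$ be the strict transform of $E$, and put $M=\mu^*(\mathcal L-K_Y-E)-\lfloor\mu^*D\rfloor$. Since $H^1(K_{Y'}+M)=0$, the map
$$H^0(K_{Y'}+E'+M)\longrightarrow H^0(E',K_{E'}+M|_{E'})$$
is surjective. Its source is contained in $H^0(\mathcal L)$, and its target is $H^0(\mathcal L|_E\otimes\mathcal J(E,D|_E))$.

**1.4.** Let $H$ be an ample $\mathbf Q$-divisor and let $\alpha>0$. For a class of rank $r$ on $X$ put
$$d=H\cdot\mathrm{ch}_1+rH^2,\qquad e=\mathrm{ch}_2+H\cdot\mathrm{ch}_1+\tfrac r2(1-\alpha^2)H^2,\qquad \mathcal Z=-e+i\alpha d .$$
Let $\mathcal A\subset D^b(X)$ consist of the complexes with cohomology only in degrees $-1$ and $0$ that satisfy the following conditions:

- $\mathcal H^{-1}$ is torsion free, and all its Harder–Narasimhan factors for the $H$-slope have $d\le0$;
- all Harder–Narasimhan factors of $\mathcal H^0/\text{torsion}$ have $d>0$.

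Then $(\mathcal Z,\mathcal A)$ is a Bridgeland stability condition, and $d\geq0$ on $\mathcal A$ (see [AB] and [MS], Section 6). The positivity lemma ([BM], Theorem 1.1) says the following. If $\mathcal E$ is a family of semistable objects of class $v$ parametrized by a smooth projective curve $\Gamma$, and $q:\Gamma\times X\to X$ is the projection, then
$$\operatorname{Im}\big(-\mathcal Z(Rq_*\mathcal E)/\mathcal Z(v)\big)\ge0 .$$

**1.5.** Let $C$ be an effective divisor on $X$. A *subcurve* of $C$ is a divisor $B=\sum b_iC_i$ with $0<B\le C$, where the $C_i$ are irreducible. We write $\ell(B)=\sum b_i$. For a line bundle $F$ on $C$,
$$\chi(F|_B)=\sum b_i\deg(F|_{C_i})-\tfrac12B\cdot(B+K).$$
The *divisorial part* of a closed subscheme $Z\subsetneq X$ is the largest effective divisor $C$ contained in $Z$. The kernel of $\mathcal O_Z\to\mathcal O_C$ has finite length. Hence $\operatorname{Pic}Z\to\operatorname{Pic}C$ is surjective. We also use that a surjection of sheaves with kernel of finite length induces an isomorphism on $H^1$.

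## 2. Multiplication maps of adjoint bundles

The goal of this section is the following criterion.

**Theorem 2.1.** *Let $N$ be a divisor on $X$ satisfying one of these conditions:*

1) *$N-K$ is nef, $N^2\ge1800$, and $N\cdot\Gamma\ge30$ for every irreducible curve $\Gamma$;*

2) *$N-\theta K$ is nef for some $\theta>4/5$, $N^2\ge d(\theta)$, and $N\cdot\Gamma\ge d(\theta)$ for every irreducible curve $\Gamma$, where $d(\theta)$ is a constant depending only on $\theta$.*

*Then for every nef divisor $G$ the multiplication map*
$$H^0(K+N)\otimes H^0(K+N+G)\longrightarrow H^0(2K+2N+G)$$
*is surjective. In particular, $K+N$ is very ample and normally generated.*

We will reduce the theorem to a statement on a subscheme of dimension at most one, which may be reducible and nonreduced and may have embedded points. We treat such subschemes first.

**Proposition 2.2.** *Let $Z\subsetneq X$ be a closed subscheme with divisorial part $C$. Let $N$ be a divisor such that*
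$$(N-B)\cdot B\ge4+\ell(B)\quad\text{for every subcurve } B \text{ of } C.$$
*Put $L=K+N$ and $L'=L+G$, with $G$ nef. Then $H^0(Z,L)\otimes H^0(Z,L')\to H^0(Z,L+L')$ is surjective.*

The idea is to split $L$ into two general line bundles of half its degree. For divisors on surfaces, arguments of this kind go back to [CF] and [F1], and the use of a minimal subcurve below is the automatic adjunction of [CFHR]. We prove the version that we need.

**Lemma 2.3.** *Let $C>0$ be a divisor on $X$, and let $F$ be a line bundle on $C$ with $\chi(F|_B)\ge2$ for every subcurve $B$. For $\tau\in T=H^1(\mathcal O_C)$ put $F_\tau=F\otimes\exp(\tau)$. Then, for $\tau$ outside a proper analytic subset of $T$, one has $H^1(\mathfrak m_xF_\tau)=0$ for all $x\in C$. In particular $H^1(F_\tau)=0$.*

*Proof.* The sheaves $\mathfrak m_xF_\tau$ form a flat family over $T\times C_{\rm red}$. So the locus $\Sigma$ where $H^1\ne0$ is a closed analytic subset. It suffices to show that its fiber $\Sigma_x\subset T$ has codimension at least $2$ for each $x$, since then the image of $\Sigma$ in $T$ is a proper analytic subset.

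Fix $x$. For a subcurve $B$, let $\mathcal F_{B,\tau}$ be the subsheaf of $F_\tau|_B$ of sections vanishing at $x$; it is all of $F_\tau|_B$ if $x\notin B$. Let $W$ be an irreducible component of $\Sigma_x$. Choose a smooth point $\tau\in W$ near which the finitely many functions $h^1(\mathcal F_{B,\tau})$ are constant on $W$. Choose $B$ minimal with $H^1(\mathcal F_{B,\tau})\neq0$. By duality there is a nonzero map $\varphi:\mathcal F_{B,\tau}\to\omega_B$.

We claim that $\varphi$ is injective. Suppose that it is not surjective at the generic point of a component $C_i$ of $B$. Then its composite with $\omega_B\to\omega_B|_{C_i}$ is zero, so its image lies in $\omega_{B-C_i}$. By duality on $B-C_i$ and 1.5, we get $H^1(\mathcal F_{B-C_i,\tau})\ne0$, which contradicts minimality. Thus $\varphi$ is an isomorphism at all generic points of $B$. Since $B$ has no embedded points, the claim follows.

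Now
$$h^0(\mathcal F_{B,\tau})=\chi(\mathcal F_{B,\tau})+h^1(\mathcal F_{B,\tau})\ge(2-1)+1=2,$$
so $U=\varphi(H^0(\mathcal F_{B,\tau}))\subset H^0(\omega_B)$ has dimension at least $2$.

The cohomology has constant dimension along $W$ near $\tau$, so every section $s$ of $\mathcal F_{B,\tau}$ deforms along $W$. Therefore $u\cup s=0$ for every vector $u\in T$ tangent to $W$ at $\tau$. Applying $\varphi$, we see that the image of $u$ in $H^1(\mathcal O_B)=H^0(\omega_B)^\vee$ annihilates $U$. As $T\to H^1(\mathcal O_B)$ is surjective, $W$ has codimension at least $2$. $\square$

(2.4) *Proof of Proposition 2.2.* If $C=0$, then $Z$ is finite and the statement is clear. Otherwise put $d_i=\lfloor L\cdot C_i/2\rfloor$. By 1.5, a line bundle $F$ on $C$ of degree at least $d_i$ on each $C_i$ satisfies
$$\chi(F|_B)\ge\tfrac12\big((N-B)\cdot B-\ell(B)\big)\ge2 .$$
Let $L_1$ be a line bundle on $C$ with degrees $d_i$, and put $L_2=L|_C-L_1$. Taking $B=C_i$ above shows that $d_i\ge1$. Hence each of
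$$L_1,\qquad L_2,\qquad L'-L_1,\qquad L'+L_1-L_2$$
has degree at least $d_i$ on $C_i$. Twisting $L_1$ by $\exp(\tau)$ twists these four bundles by $\exp(\tau)$, $\exp(-\tau)$, $\exp(-\tau)$ and $\exp(2\tau)$. We may therefore assume that all four satisfy the conclusion of Lemma 2.3.

Extend $L_1$ to $Z$, and define $L_2$ on $Z$ by the same formula. By 1.5, all four bundles have vanishing $H^1$ on $Z$, and $H^1(Z,\mathfrak m_xL_i)=0$ for every $x\in Z$. So $L_1$ and $L_2$ are globally generated. Since $\dim Z=1$, two sections generate each of them, and we have exact sequences
$$0\longrightarrow L_i^{-1}\longrightarrow\mathcal O_Z^{\oplus2}\longrightarrow L_i\longrightarrow0 .$$
Tensor the first with $L'$ and the second with $L'+L_1$. We obtain that
$$H^0(L_1)\otimes H^0(L')\to H^0(L'+L_1)\quad\text{and}\quad H^0(L_2)\otimes H^0(L'+L_1)\to H^0(L+L')$$
are surjective. Since $H^0(L_1)\cdot H^0(L_2)\subset H^0(Z,L)$, the proposition follows. $\square$

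The passage from the surface to a subscheme is the content of the next result.

**Proposition 2.5.** *Let $N$ be an ample divisor, and let $\kappa,\beta,\gamma,t$ be positive rational numbers with $\gamma<1$. Put*
$$c=\frac\kappa2+\beta,\qquad s=\kappa+4c,\qquad \delta=\gamma\Big(\kappa+2c+\frac2t\Big).$$
*Assume that:*

(i) *$\kappa N-K$ is nef;*

(ii) *$\beta^2N^2\ge8$, and $\beta N\cdot\Gamma\ge2$ for every irreducible curve $\Gamma$;*

(iii) *$N^2>\frac16s^2t^4+\frac43st^3+4t^2$;*

(iv) *$(2-\gamma)c+\gamma/t<1$ and $\delta<1$.*

*Then there is a closed subscheme $Z\subsetneq X$, with ideal $\mathcal J$ and divisorial part $C$, such that for every nef divisor $G$:*

a) *$N\cdot C\le\delta N^2$;*

b) *$H^1(\mathcal O(K+N+G)\otimes\mathcal J)=0$;*

c) *$H^0(\mathcal O(2K+2N+G)\otimes\mathcal J)$ is contained in the image of $H^0(K+N)\otimes H^0(K+N+G)$.*

Its proof uses a nef class and an effective class on $Y$. The nef class is the one found on Hilbert schemes of points in [B+] and [BFPS], Theorem 7.2. We include a proof of the form with rational coefficients used here.

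**Lemma 2.6.** *Let $H$ be an ample $\mathbf Q$-divisor with $H^2\ge8$ and $H\cdot\Gamma\ge2$ for every irreducible curve $\Gamma$. Then $\frac12\widetilde K+\widetilde H-E$ is nef on $Y$.*

*Proof.* Take $\alpha^2=1-4/H^2\ge\frac12$ in 1.4. Then $e=\mathrm{ch}_2+H\cdot\mathrm{ch}_1+2r$. The ideal $I_S$ of a subscheme $S$ of length $2$ belongs to $\mathcal A$, and has $d=H^2$ and $e=0$.

We first show that $I_S$ is semistable, that is, $e(F)\le0$ for every nonzero subobject $F\subset I_S$ in $\mathcal A$. By the long exact sequence of cohomology sheaves, $F$ is a torsion free sheaf, say of rank $r$. Its Harder–Narasimhan factors $F_i$ have $d(F_i)>0$, and $\sum d(F_i)=d(F)\le H^2$. Bogomolov's inequality and the Hodge index theorem give
$$e(F)\le\sum_i\frac{d(F_i)^2}{2\operatorname{rk}(F_i)H^2}-\frac{r\alpha^2H^2}2\le\frac{H^2}2(1-r\alpha^2).$$
This settles the case $r\ge2$.

If $r=1$, then $F$ is a subsheaf $I_{S'}(-D)$ of $I_S$, with $S'$ finite and $D\ge0$, and
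$$e(F)=2+\tfrac12D^2-H\cdot D-\operatorname{length}S'.$$
If $D=0$, then $S'\supset S$, so $e(F)\le0$. Suppose that $D>0$ and put $x=H\cdot D$. Then $2\le x<H^2$, because $d(F)>0$, and $D^2\le x^2/H^2<x$. We need $2+\frac12D^2\le x$. This is clear if $D^2\le0$ or $x\ge4$. In the remaining case $D^2<16/8$, so $D^2=1$ and $x\ge\sqrt8>5/2$. Thus $I_S$ is semistable.

Let $Y_1,Y_2\subset Y\times X$ be the graphs of $p_1,p_2$. They meet along a copy of $E$, so their union $\mathcal S$ fits in an exact sequence
$$0\longrightarrow\mathcal O_{Y_1}(-E)\longrightarrow\mathcal O_{\mathcal S}\longrightarrow\mathcal O_{Y_2}\longrightarrow0 .$$
In particular $\mathcal S$ is a flat family of subschemes of length $2$.

Let $u:\Gamma\to Y$ be a morphism from a smooth projective curve. Put $u_i=p_i\circ u$, and let $\mathcal E$ be the pullback of the ideal of $\mathcal S$ to $\Gamma\times X$. In the numerical Grothendieck group, $[Rq_*\mathcal E]=\chi(\mathcal O_\Gamma)[I_S]-w$, where
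$$w=[Ru_{1*}\mathcal O_\Gamma(-u^*E)]+[Ru_{2*}\mathcal O_\Gamma]-2\chi(\mathcal O_\Gamma)[\mathrm{pt}].$$
The class $w$ has rank $0$, first Chern class $u_{1*}\Gamma+u_{2*}\Gamma$, and Euler characteristic $-\deg u^*E$. By Riemann–Roch,
$$e(w)=\deg u^*\big(\tfrac12\widetilde K+\widetilde H-E\big).$$
Since $\mathcal Z(I_S)=i\alpha H^2$, the positivity lemma reads $e(w)/(\alpha H^2)\ge0$. $\square$

**Lemma 2.7.** *Under the hypotheses of Proposition 2.5, the class $c\widetilde N-E$ is nef. Moreover, for $k\gg0$ there is a nonzero section of $k\widetilde N$ vanishing to order at least $tk$ along $E$.*

*Proof.* We have
$$c\widetilde N-E=\big(\tfrac12\widetilde K+\beta\widetilde N-E\big)+\tfrac12(\kappa\widetilde N-\widetilde K).$$
This is nef by (i), (ii) and Lemma 2.6. Its restriction $\eta=\xi+2c\rho^*N$ to $E$ is then nef. Writing $N$ also for $\rho^*N$, we have on $E$
$$\eta N^2=(N^2),\qquad \eta^2N=(K+4cN)\cdot N\le s(N^2),\qquad \eta^3\le s^2(N^2),$$
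where $(N^2)$ is the self-intersection on $X$. The last inequality follows from the Hodge-type inequality $\eta^3\cdot\eta N^2\le(\eta^2N)^2$ ([L], 1.6).

By Fujita's vanishing theorem ([L], 1.4.35), there is a very ample divisor $P$ on $E$ such that $P+M$ has no higher cohomology for every nef $M$. Choose $m_0\geq0$ such that $mN$ is effective for all $m\ge m_0$, and put $m_j=\lceil2cj\rceil+m_0$. Then $j\xi+(2k+m_j)N$ is nef. Hence, uniformly for $0\le j<tk$,
$$\begin{aligned}h^0(E,j\xi+2kN)&\le\chi\big(P+j\xi+(2k+m_j)N\big)=\tfrac16(j\eta+2kN)^3+O(k^2)\\&\le\tfrac16(N^2)\,(s^2j^3+6sj^2k+12jk^2)+O(k^2).\end{aligned}$$
Summing over $j$, we see that vanishing to order $tk$ along $E$ imposes at most
$$\tfrac14(N^2)\,k^4\big(\tfrac16s^2t^4+\tfrac43st^3+4t^2\big)+O(k^3)$$
conditions. On the other hand,
$$h^0(Y,k\widetilde N)=h^0(X,kN)^2=\tfrac14(N^2)^2k^4+O(k^3).$$
The lemma follows from (iii). $\square$

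(2.8) *Proof of Proposition 2.5.* Take a section $\tilde\sigma$ as in Lemma 2.7, and let $j\ge tk$ be its exact order along $E$. The effective $\mathbf Q$-divisor
$$D=\tfrac1j(\operatorname{div}\tilde\sigma-jE)\sim_{\mathbf Q}\tfrac kj\widetilde N-E$$
does not contain $E$. We have $D|_E=\frac1j\operatorname{div}\sigma$, where the leading term $\sigma$ of $\tilde\sigma$ is a nonzero element of
$$H^0(E,j\xi+2k\rho^*N)=H^0(X,S^j\Omega_X\otimes\mathcal O(2kN)).$$
Locally on $X$, the section $\sigma$ is a binary form of degree $j$. Let $\mathfrak a\subset\mathcal O_X$ be the ideal generated by its coefficients. We define $Z$ by the ideal
$$\mathcal J=\mathcal J(\mathfrak a^{\gamma/j}).$$

We first prove a) and b). Since $\Omega_X$ has rank $2$, we have $(S^j\Omega_X)^\vee\simeq S^j\Omega_X\otimes\mathcal O(-jK)$. So $\sigma$ defines a surjection
$$S^j\Omega_X\longrightarrow\mathfrak a\otimes\mathcal O(jK+2kN).$$
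Let $\nu:X'\to X$ be a log resolution of $\mathfrak a$, with $\mathfrak a\mathcal O_{X'}=\mathcal O(-F)$. Since $\eta$ is nef, the $\mathbf Q$-twisted bundle $\Omega_X\langle2cN\rangle$ is nef. So are its symmetric powers, their pullbacks, and the quotients of these ([L], 6.2.12). Therefore $\nu^*(jK+2kN+2cjN)-F$ is nef. By (i) and $k/j\le1/t$, it follows that
$$\delta\,\nu^*N-\tfrac\gamma jF\quad\text{is nef.}\tag{2.8.1}$$
The divisorial part of $Z$ is $C=\lfloor\frac\gamma j\nu_*F\rfloor$. Intersecting (2.8.1) with $\nu^*N$ gives a). Since $\delta<1$, the class $\nu^*(N+G)-\frac\gamma jF$ is nef and big, and 1.2 gives b).

Next we claim that
$$\mathcal J\cdot\mathcal O_E\subset\mathcal J(E,\gamma D|_E).\tag{2.8.2}$$
Let $Q\ne0$ be a binary form of degree $j$, and let $\|Q\|$ be the maximum of $|Q|$ on the unit sphere of $\mathbf C^2$. Write $Q=\lambda\, l_1\cdots l_j$, with linear forms $l_i$ of norm $1$. Then $\|Q\|\le|\lambda|$. Evaluating on unit vectors and integrating with respect to the Fubini–Study measure, Hölder's inequality gives
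$$\int_{\mathbf P^1}|Q|^{-2\gamma/j}\le|\lambda|^{-2\gamma/j}\prod_{i=1}^j\Big(\int_{\mathbf P^1}|l_i|^{-2\gamma}\Big)^{1/j}\le C_\gamma\|Q\|^{-2\gamma/j}.$$
The constant $C_\gamma$ is finite because $\gamma<1$, and it does not depend on $Q$.

If $f$ is a local section of $\mathcal J$, then $|f|^2\|\sigma\|^{-2\gamma/j}$ is locally integrable on $X$, by 1.2. Apply the estimate above on each fiber of $\rho$. By Fubini's theorem, $|\rho^*f|^2|\sigma|^{-2\gamma/j}$ is locally integrable on $E$. This proves (2.8.2).

Finally, let $\mathcal L=p_1^*(K+N)+p_2^*(K+N+G)$. Then
$$\mathcal L-K_Y-E-\gamma D\sim_{\mathbf Q}(2-\gamma)(c\widetilde N-E)+\Big(1-(2-\gamma)c-\frac{\gamma k}j\Big)\widetilde N+p_2^*G .$$
This is nef and big, by Lemma 2.7 and (iv). By 1.3 and (2.8.2), the pullback to $E$ of any section of $\mathcal O(2K+2N+G)\otimes\mathcal J$ extends to $Y$. By 1.1 this is c). $\square$

(2.9) *Proof of Theorem 2.1.* In both cases $N$ is ample, by Nakai's criterion. We first check the hypotheses of Propositions 2.5 and 2.2.

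In case 1), take
$$\kappa=1,\qquad\beta=\tfrac1{15},\qquad\gamma=\tfrac38,\qquad t=5,$$
so that $c=\frac{17}{30}$ and $s=\frac{49}{15}$. Conditions (i) and (ii) are the hypotheses of the theorem. The right-hand side of (iii) is less than $1757$. Condition (iv) holds because
$$(2-\gamma)c+\gamma/t=\tfrac{239}{240},\qquad\delta=\tfrac{19}{20}.$$
Let $Z$ and $C$ be given by Proposition 2.5. Let $B$ be a subcurve of $C$, and put $x=N\cdot B$. Then $30\le x\le\frac{19}{20}N^2$ and $\ell(B)\le x/30$. By the Hodge index theorem,
$$(N-B)\cdot B-\ell(B)\ge x\Big(\frac{29}{30}-\frac x{N^2}\Big).$$
The right-hand side is at least $14$ if $x\le N^2/2$, and at least $N^2/120\ge15$ otherwise. So Proposition 2.2 applies to $Z$.

In case 2), we may decrease $\theta$ slightly and assume that it is rational. Take $\kappa=1/\theta<5/4$ and $\gamma=2/5$. As $\beta\to0$ and $t\to\infty$, both $(2-\gamma)c+\gamma/t$ and $\delta$ tend to $4\kappa/5<1$. Fix $\beta$ and $t$, depending only on $\theta$, such that (iv) holds. Then choose $d=d(\theta)$ so large that $N^2\ge d$ and $N\cdot\Gamma\ge d$ imply (ii) and (iii), and so that $d(1-\delta)\ge5$. For a subcurve $B$ of $C$ we get
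$$(N-B)\cdot B-\ell(B)\ge(N\cdot B)(1-\delta-1/d)\ge4 .$$
So Proposition 2.2 applies again.

Put $L=K+N$ and $L'=L+G$, and consider the commutative diagram
$$\begin{matrix}H^0(X,L)\otimes H^0(X,L')&\longrightarrow&H^0(Z,L)\otimes H^0(Z,L')\\ \downarrow&&\downarrow\\ H^0(X,L+L')&\longrightarrow&H^0(Z,L+L').\end{matrix}$$
The top arrow is surjective by Proposition 2.5 b). The right arrow is surjective by Proposition 2.2. The kernel of the bottom arrow lies in the image of the left arrow, by Proposition 2.5 c). Hence the left arrow is surjective.

Since $N$ has degree at least $5$ on every curve, the cone theorem shows that $K+\frac35N$ is nef, so $L$ is ample. Taking $G=(m-1)L$ for all $m\ge1$, we conclude that $L$ is normally generated. $\square$

## 3. The canonical ring of a surface of general type

We now specialize to $N=K$. Write $R_m=H^0(mK)$.

**Theorem 3.1.** *Assume that $K^2\ge1800$ and that $K\cdot\Gamma\ge30$ for every irreducible curve $\Gamma$. Then:*

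1) *$R_2\cdot R_m=R_{m+2}$ for every $m\ge2$;*

2) *$|mK|$ embeds $X$ as a projectively normal variety for every $m\ge2$;*

3) *the canonical ring of $X$ is generated in degree at most $3$.*

*Proof.* For 1), apply Theorem 2.1 with $N=K$ and $G=(m-2)K$. For 2), apply it with $N=(m-1)K$. Statement 3) follows from 1). $\square$

**Corollary 3.2.** *Let $X$ be a minimal surface of general type with $K^2\ge1800$. Then either the conclusions of Theorem 3.1 hold, or $X$ contains an irreducible curve $\Gamma$ with $K\cdot\Gamma\le29$ and $\Gamma^2\le0$. In particular, the conclusions hold if $X$ has Picard number one.*

*Proof.* If $K\cdot\Gamma\le29$, the Hodge index theorem gives $\Gamma^2\le29^2/1800<1$. $\square$

## 4. Examples

The first two examples show in what sense Theorem 3.1 is optimal. The third explains why Lemma 2.6 alone does not reach the bicanonical bundle.

**Example 4.1.** *The hypothesis on curves cannot be omitted, however large $K^2$ is.*

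Let $X=C_1\times C_2$, where $C_1$ has genus $2$ and $C_2$ has genus $g\ge2$. Then $K^2=8(g-1)$. The sections of $2K_{C_1}$ come from $\mathbf P^1$, so their products span a subspace of dimension $5$ in the $7$-dimensional space $H^0(4K_{C_1})$. By the Künneth formula, $R_2\cdot R_2\ne R_4$. $\square$

**Example 4.2.** *There are surfaces satisfying the hypotheses of Theorem 3.1 for which $|K|$ has a base curve and the canonical ring needs generators of degree $3$.*

Let $X$ be the symmetric square of a hyperelliptic curve $C$ of genus $g\ge33$. Let $x$ be the ample class of the curve $p+C$, and let $\vartheta$ be the pullback of the theta divisor, which is nef. Then $K\equiv\vartheta+(g-3)x$ (see [ACGH], Chapter VII). Hence $K\cdot\Gamma\ge30$ for every curve $\Gamma$, and $K^2=(g-1)(4g-9)>1800$.

Every section in $R_1=\Lambda^2H^0(K_C)$ vanishes on the rational curve of divisors in the $g^1_2$. Since $3K$ is base point free, $R_1\cdot R_2\ne R_3$. These surfaces have irregularity $g$. $\square$

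**Example 4.3.** *There are surfaces satisfying the hypotheses of Theorem 3.1 for which $\widetilde K-2E$ is not nef.*

Let $X$ be a double plane branched along a smooth curve of degree $2n$, with $n\ge33$. Let $h$ be the pullback of a line, and let $\Gamma\equiv nh$ be the ramification curve. Then $K=(n-3)h$ and $h^2=2$, so the hypotheses hold.

The involution splits $\Omega_X|_\Gamma$ as $\omega_\Gamma\oplus\mathcal O_\Gamma(-\Gamma)$. The second summand defines a curve in $E$ on which $\widetilde K-2E$ has degree
$$2(K-\Gamma)\cdot\Gamma=-12n<0 .\qquad\square$$

## 5. Adjoint bundles of an ample divisor

When $N-K$ is sufficiently positive, no subscheme $Z$ is needed and the constants are much smaller.

**Proposition 5.1.** *Let $H$ be as in Lemma 2.6, and let $N$ be a divisor such that $N-K-2H$ is ample. Then*
$$H^0(K+N)\otimes H^0(K+N+G)\longrightarrow H^0(2K+2N+G)$$
*is surjective for every nef divisor $G$.*

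*Proof.* With $\mathcal L$ as in (2.8), the class
$$\mathcal L-K_Y-E=2\big(\tfrac12\widetilde K+\widetilde H-E\big)+(\widetilde N-\widetilde K-2\widetilde H)+p_2^*G$$
is nef and big. Apply 1.3 with $D=0$. $\square$

**Corollary 5.2.** *Let $A$ be an ample divisor on a smooth projective surface. The following bundles are very ample and normally generated:*

1) *$2K+mA$, for every $m\ge7$;*

2) *$K+mA$, for every $m\ge43$ such that $mA-K$ is nef;*

3) *$3K$, if $K^2\ge50$ and $K\cdot\Gamma\ge5$ for every irreducible curve $\Gamma$.*

*Proof.* For 1), apply Proposition 5.1 with $N=K+mA$ and $H=3A$. The bundle $2K+mA$ is ample because $K+3A$ is nef, so we may take its multiples as $G$. For 2), apply Theorem 2.1 with $N=mA$. For 3), apply Proposition 5.1 with $N=2K$ and $H=\frac25K$. $\square$

## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, *Geometry of algebraic curves, I*, Springer, 1985.

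[AB] D. Arcara and A. Bertram, *Bridgeland-stable moduli spaces for $K$-trivial surfaces*, J. Eur. Math. Soc. **15** (2013), 1–38.

[BL] P. Bangere and J. Lacini, *Syzygies of adjoint linear series on projective varieties*, Duke Math. J. **174** (2025), 473–499.

[BM] A. Bayer and E. Macrì, *Projectivity and birational geometry of Bridgeland moduli spaces*, J. Amer. Math. Soc. **27** (2014), 707–752.

[BFPS] A. Bertram, J. Fleck, L. Pan and J. Sullivan, *Two new extensions of Reider's theorem on algebraic surfaces*, arXiv:2604.21242.

[B+] B. Bolognese, J. Huizenga, Y. Lin, E. Riedl, B. Schmidt, M. Woolf and X. Zhao, *Nef cones of Hilbert schemes of points on surfaces*, Algebra Number Theory **10** (2016), 907–930.

[Bo] E. Bombieri, *Canonical models of surfaces of general type*, Publ. Math. IHÉS **42** (1973), 171–219.

[CF] F. Catanese and M. Franciosi, *Divisors of small genus on algebraic surfaces and projective embeddings*, Israel Math. Conf. Proc. **9** (1996), 109–140.

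[CFHR] F. Catanese, M. Franciosi, K. Hulek and M. Reid, *Embeddings of curves and surfaces*, Nagoya Math. J. **154** (1999), 185–220.

[CP] F. Caucci and J. Park, *Counterexamples to Mukai's conjecture on syzygies of algebraic varieties*, arXiv:2612.39869.

[Ci] C. Ciliberto, *Sul grado dei generatori dell'anello canonico di una superficie di tipo generale*, Rend. Sem. Mat. Univ. Politec. Torino **41** (1983).

[EL] L. Ein and R. Lazarsfeld, *Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension*, Invent. Math. **111** (1993), 51–67.

[F1] M. Franciosi, *Adjoint divisors on algebraic curves*, Adv. Math. **186** (2004), 317–333.

[F2] M. Franciosi, *On the canonical ring of curves and surfaces*, arXiv:1107.0579.

[GP1] F. J. Gallego and B. P. Purnaprajna, *Projective normality and syzygies of algebraic surfaces*, J. Reine Angew. Math. **506** (1999), 145–180.

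[GP2] F. J. Gallego and B. P. Purnaprajna, *On the canonical ring of covers of surfaces of minimal degree*, arXiv:math/0111052.

[G] M. L. Green, *The canonical ring of a variety of general type*, Duke Math. J. **49** (1982), 1087–1113.

[Ko] K. Kodaira, *Pluricanonical systems on algebraic surfaces of general type*, J. Math. Soc. Japan **20** (1968), 170–192.

[L] R. Lazarsfeld, *Positivity in algebraic geometry, I and II*, Springer, 2004.

[LPP] R. Lazarsfeld, G. Pareschi and M. Popa, *Local positivity, multiplier ideals, and syzygies of abelian varieties*, Algebra Number Theory **5** (2011), 185–196.

[MS] E. Macrì and B. Schmidt, *Lectures on Bridgeland stability*, arXiv:1607.01262.

[M] D. Mumford, *Varieties defined by quadratic equations*, in Questions on Algebraic Varieties, CIME, Rome, 1970, 30–100.

[R] I. Reider, *Vector bundles of rank 2 and linear systems on algebraic surfaces*, Ann. of Math. **127** (1988), 309–316.
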